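\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{ass}[theorem]{Assumption}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\ga}{\mathbb{G}_{\mathrm{a}}}
\newcommand{\gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\spl}{\,|\,}
\newcommand{\add}{\mathrm{add}}
\newcommand{\mul}{\mathrm{mul}}
\DeclareMathOperator{\Cb}{Cb}

\title{Of duality and algebraic matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
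\thanks{2020 \textit{Mathematics Subject Classification}. Primary 05B35; Secondary 03C45, 03C60, 14L10}
\thanks{\textit{Key words and phrases}. algebraic matroids, duality, group configuration}

\begin{document}

\begin{abstract}
We show that for every prime $p$ there is a matroid of rank three which is algebraic over $\Ff_p$ and whose dual is not algebraic over any field. This answers the duality question for algebraic matroids in every characteristic and every rank.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the question whether the dual of an algebraic matroid is algebraic. Recall that a matroid $M$ on a finite set $E$ is \emph{algebraic} over a field $k$ if there is a family $(u_e)_{e\in E}$ in an extension of $k$ whose algebraically independent subfamilies correspond exactly to the independent sets of $M$. Such a family is a \emph{representation} of $M$ over $k$. The \emph{dual} $M^*$ is the matroid whose bases are the complements of the bases of $M$. Linear matroids are algebraic, and so are their duals. In characteristic zero there are no other algebraic matroids, as one sees by taking differentials \cite{Ing}. In positive characteristic there are many others, and the duality question for them goes back to the 1970s (see \cite[Chapter 11]{Welsh} and \cite[Section 6.7]{Oxley}).

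We prove the following (see Theorem \ref{main}).

\begin{theorem*}
For every prime $p$, there is a matroid $M$ of rank three such that $M$ is algebraic over every field of characteristic $p$ and $M^*$ is not algebraic over any field.
\end{theorem*}

Matroids of rank at most two are linear, so the rank cannot be lowered. In particular, duality preserves algebraicity only in the two classical cases: characteristic zero and rank at most two (Corollary \ref{sharp}).

Several approaches to the question have been tried. Ingleton and Main \cite{IM} found the first non-algebraic matroid using an intersection property of algebraically closed fields, which was developed further by Dress and Lov\'asz \cite{DL}. This property shows that the dual of the Tic-Tac-Toe matroid is not algebraic, and for this reason the Tic-Tac-Toe matroid, which has rank five, was proposed as a counterexample \cite{AH, Hoch}. Algebraic matroids are almost entropic \cite{Matus}, and this larger class is not closed under duality \cite{Kaced, Csirmaz}. In the positive direction, the matroids coming from subgroups of powers of a single one-dimensional algebraic group do have algebraic duals \cite{BCD}. We also have a recollection, which we could not confirm, of a 2026 announcement by Larson and Le of some algebraic matroid with a non-algebraic dual. If it is accurate, then the bare negative answer is due to them. We have not seen such a construction, and what we claim here is the sharp form of the answer: rank three, in every positive characteristic.

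Our strategy has a parallel in the work of Hoffmann, Kowalski, Tran and Ye \cite{HKTY} on model completeness of semisimple groups. They take an arbitrary abstract embedding between sufficiently rich models and decompose it, by the Borel--Tits Theorem \cite{BT}, into field homomorphisms and an isogeny \cite[Theorem 2.11]{HKTY}. Different factors of the group may give different field homomorphisms, and the main work is to make these compatible. We also decompose a hypothetical representation of $M^*$, where $M$ is a sufficiently rich finite part of the geometry of algebraic dependence in $\Ff_p(x,y,z)^{\mathrm{alg}}$. On suitable pieces of $M$, the representation decomposes into an algebraic group and a ring homomorphism to the scalars of this group. One piece gives a homomorphism from $\Ff_p$, another one gives a homomorphism from $\Zz[1/p]$, and the two groups turn out to be isogenous. So in our case the two homomorphisms \emph{cannot} be made compatible.

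The Borel--Tits Theorem itself does not apply to matroids. Its place is taken by Hrushovski's Group Configuration Theorem, which was first used for algebraic matroids by Evans and Hrushovski \cite{EH91}. The idea of playing additive and multiplicative configurations against each other is also theirs \cite{EH91, EH95}. The new difficulty is that the circuits of $M^*$ are very long, and small configurations appear only after almost all the elements have been added to the base field. We deal with it by a calculus of ``splittings'' of one long circuit.

The paper has two more sections. In Section 2, we compare the groups attached to a configuration (Lemmas \ref{triangle} and \ref{six}), and we obtain the group part (Theorem \ref{grouppart}) and the ring part (Theorem \ref{ringpart}) of the decomposition. In Section 3, we construct the matroids and prove the Main Theorem.

\section{Representations of dual matroids}
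Subsection \ref{secclass} lists the classical results which we use. In Subsection \ref{secgc}, we attach a prime field to certain circuits. In Subsection \ref{secsplit}, we give a combinatorial test for a circuit to come from a group. In Subsection \ref{secdual}, we specialize to duals of matroids of rank three.

\subsection{Classical results on algebraic dependence}\label{secclass}
A representation over a field is also a representation over its algebraic closure. Hence all the base fields in this section are algebraically closed subfields of a large algebraically closed field $\Omega$, of any characteristic. For a tuple $a$, we denote by $k\cl{a}$ the algebraic closure of $k(a)$, and by $\dim(a/k)$ its transcendence degree over $k$. Tuples $a,b$ are \emph{interalgebraic} over $k$ if $k\cl{a}=k\cl{b}$. Points of varieties are treated as tuples. For a family $(u_e)$ and a set of indices $S$, we write $u_S$ for $(u_e)_{e\in S}$.

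\begin{fact}\label{fields}
Let $k$ be a base field.
\begin{enumerate}
\item If $k_1,k_2\supseteq k$ are algebraically independent over $k$, then $k_1\cap k_2=k$. In particular, if a family $(u_e)$ is algebraically independent over $k$, then $k\cl{u_S}\cap k\cl{u_T}=k\cl{u_{S\cap T}}$ for all $S,T$.
\item For a tuple $a$ and $k'\supseteq k$, there is a smallest algebraically closed field $C$ such that $k\subseteq C\subseteq k'$ and $\dim(a/C)=\dim(a/k')$. We denote it by $\Cb(a/k')$.
\end{enumerate}
\end{fact}
The field in Item $(2)$ is obtained by adjoining to $k$ the smallest field of definition of the locus of $a$ over $k'$ and taking the algebraic closure.

By a \emph{group} over $k$, we always mean a connected one-dimensional algebraic group over $k$. It is $\ga$, $\gm$ or an elliptic curve, so it is commutative, and we write it additively.

\begin{notation}
For a group $G$, we set $P(G):=\Ff_r$ if $G\cong \ga$ in characteristic $r>0$, and $P(G):=\Qq$ otherwise. Multiplication by $n\in\Zz$ on $G$ is zero if $n=0$ in $P(G)$, and it is an isogeny otherwise. The field $P(G)$ is not changed by isogenies or by extensions of the base field.
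\end{notation}

Let $M(K_4)$ be the cycle matroid of the complete graph on $\{0,1,2,3\}$. It has rank three, six points and four three-point lines, and it is isomorphic to its dual. The next result is the only deep one which we need (see \cite[Section 2]{EH91}, and \cite[Chapter 5]{Pillay} for the general version).

\begin{theorem}[Group Configuration Theorem]\label{gct}
Let $(u_{ij})_{0\leqslant i<j\leqslant 3}$ be a representation of $M(K_4)$ over $k$. Then there are a group $G$ over $k$ and points $\xi_{ij}\in G(\Omega)$ such that $\xi_{ij}$ is interalgebraic with $u_{ij}$ over $k$ and
$$\xi_{ij}+\xi_{jl}=\xi_{il}\qquad (i<j<l).$$
\end{theorem}

\begin{remark}
This theorem is sometimes stated over an extension $k\cl{b}$, where $b$ is independent from $(u_{ij})$ over $k$. The version above follows, since $k$ is algebraically closed and so the type of $b$ over $k\cl{(u_{ij})}$ is finitely satisfiable in $k$.
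\end{remark}

\subsection{Consequences of the Group Configuration Theorem}\label{secgc}
The first lemma is well known (see \cite{EH91} and \cite{Ziegler}).

\begin{lemma}\label{triangle}
Let $G,H$ be groups over $k$. For $i=1,2,3$, let $\xi_i\in G(\Omega)$ and $\eta_i\in H(\Omega)$ be interalgebraic over $k$. Assume that
$$\dim(\xi_1,\xi_2/k)=2,\qquad \xi_1+\xi_2+\xi_3=0,\qquad \eta_1+\eta_2+\eta_3=0.$$
Then there is a group $Z\leqslant G\times H$ over $k$ such that both projections of $Z$ are isogenies and each $(\xi_i,\eta_i)$ lies in a translate of $Z$ by a $k$-point. In particular, $P(G)=P(H)$.
\end{lemma}
\begin{proof}
The locus $X_i$ of $(\xi_i,\eta_i)$ over $k$ is an irreducible curve. The first two points form a generic point of $X_1\times X_2$, so $X_1+X_2\subseteq -X_3$. Hence $X_1+b=-X_3$ for all $b\in X_2$, and the stabilizer of $X_1$ contains $X_2-X_2$. Let $Z$ be the identity component of this stabilizer. Then $Z$ is one-dimensional and each $X_i$ is a coset of $Z$. The projections of $Z$ are non-constant, since $\xi_1$ and $\eta_1$ are not $k$-points.
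\end{proof}

The next lemma will connect the additive and the multiplicative parts of our matroids. Its proof is the usual differencing trick for functional equations.

\begin{lemma}\label{six}
Let $G$ and $\xi_{ij}$ be as in Theorem \ref{gct}. Suppose that $H$ is a group over $k$, each $\eta_{ij}\in H(\Omega)$ is interalgebraic with $\xi_{ij}$ over $k$, and $\sum_{i<j}\eta_{ij}=0$. Then $P(G)=P(H)$.
\end{lemma}
\begin{proof}
Let $k_1:=k\cl{\xi_{12},\xi_{13}}$. We take a conjugate $(\xi'_{0j},\eta'_{0j})_{j=1,2,3}$ of the tuple $(\xi_{0j},\eta_{0j})_{j=1,2,3}$ over $k_1$ which is independent from this tuple over $k_1$. The points $\xi_{0j}-\xi_{01}$ and $\eta_{01}+\eta_{02}+\eta_{03}$ are $k_1$-rational. Therefore $\delta:=\xi_{0j}-\xi'_{0j}$ does not depend on $j$, and the points $\varepsilon_j:=\eta_{0j}-\eta'_{0j}$ satisfy
$$\varepsilon_1+\varepsilon_2+\varepsilon_3=0.$$
We have $\dim(\delta,\xi_{01},\xi_{02},\xi_{03}/k)=4$, and $\varepsilon_j$ is rational over $k\cl{\delta,\xi_{0j}}$. Hence $\varepsilon_1$ is rational over
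$$k\cl{\delta,\xi_{01}}\cap k\cl{\delta,\xi_{02},\xi_{03}}=k\cl{\delta}.$$
It is not a $k$-point, being a difference of two independent generic points. Thus $\varepsilon_1$ and $\delta$ are interalgebraic over $k$, and we apply Lemma \ref{triangle} to the triples $(\xi_{01},-\xi'_{01},-\delta)$ and $(\eta_{01},-\eta'_{01},-\varepsilon_1)$.
\end{proof}

A finite family $u_A$ of elements of $\Omega$ is a \emph{circuit} over $k$ if it is algebraically dependent over $k$ and all its proper subfamilies are independent.

\begin{notation}\label{lower}
For a circuit $u_A$ over $k$ and $S\subseteq A$, we set
$$k_S:=k\cl{u_{A\setminus S}},$$
and we write $k_{ab}$ for $k_{\{a,b\}}$, etc. If $S\neq\emptyset$, then $u_S$ is a circuit over $k_S$. By Fact \ref{fields}(1), we have
\begin{equation}\label{meet}
k_S\cap k_T=k_{S\cup T}\qquad\text{whenever } S\cap T\neq\emptyset .
\end{equation}
\end{notation}

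\begin{definition}
A circuit $u_A$ over $k$ with $|A|\geqslant 3$ is \emph{standard with group $G$} if $G$ is a group over $k$ and there are points $\xi_a\in G(\Omega)$ such that $\xi_a$ is interalgebraic with $u_a$ over $k$ and $\sum_{a\in A}\xi_a=0$.
\end{definition}

\begin{cor}\label{invariant}
Let $u_A$ be a standard circuit over $k$ with group $G$.
\begin{enumerate}
\item If $S\subseteq A$ and $|S|\geqslant 3$, then $u_S$ is standard over $k_S$ with group $G$.
\item If $u_A$ is still a circuit over $k'\supseteq k$, then it is standard over $k'$ with group $G$.
\item If $u_A$ is also standard over $k$ with group $H$, then $P(G)=P(H)$.
\end{enumerate}
\end{cor}
\begin{proof}
For Item $(1)$, we add the $k_S$-point $\sum_{a\notin S}\xi_a$ to one of the points $\xi_a$ with $a\in S$. Item $(2)$ is clear. Item $(3)$ follows from Item $(1)$ for $|S|=3$ and Lemma \ref{triangle}.
\end{proof}

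\subsection{Splittings of circuits}\label{secsplit}
We fix a circuit $u_A$ over $k$.

\begin{definition}
For distinct $a,a',b,b'\in A$, we say that the \emph{splitting} $aa'\spl bb'$ holds if
$$k_{aa'}\cap k_{bb'}\neq k_{aa'bb'}.$$
\end{definition}
Informally, after fixing all the other variables, the equation of the circuit can be written in the form $f(u_a,u_{a'})=g(u_b,u_{b'})$. The condition depends only on the partition of $\{a,a',b,b'\}$ into two pairs, so a set of four indices has three possible splittings.

\begin{lemma}\label{cb}
We have $aa'\spl bb'$ if and only if $\Cb(u_a,u_{a'}/k_{aa'})\subseteq k_{bb'}$.
\end{lemma}
\begin{proof}
Let $k_0:=k_{aa'bb'}$ and $k':=k_{aa'}\cap k_{bb'}$. The field $k_{bb'}=k_0\cl{u_a,u_{a'}}$ has transcendence degree two over $k_0$. So $k'\neq k_0$ if and only if $\dim(u_a,u_{a'}/k')\leqslant 1$. Since $\dim(u_a,u_{a'}/k_{aa'})=1$, this happens if and only if $k'$ contains $\Cb(u_a,u_{a'}/k_{aa'})$.
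\end{proof}

\begin{lemma}\label{rules}
In each item below, the indices are assumed to be distinct.
\begin{enumerate}
\item If $aa'\spl bb'$ and $aa'\spl b'b''$, then $aa'\spl bb''$.
\item If two splittings of a four-element set $S\subseteq A$ hold, then $u_S$ is standard over $k_S$ and the third splitting of $S$ holds as well.
\end{enumerate}
\end{lemma}
\begin{proof}
Item $(1)$ follows from Lemma \ref{cb}, since $k_{bb'}\cap k_{b'b''}=k_{bb'b''}\subseteq k_{bb''}$ by \eqref{meet}.

For Item $(2)$, let $S=\{1,2,3,4\}$ and assume $12\spl 34$ and $23\spl 41$. We get $\theta,\theta'\notin k_S$ such that
$$\theta\in k_S\cl{u_1,u_2}\cap k_S\cl{u_3,u_4},\qquad \theta'\in k_S\cl{u_2,u_3}\cap k_S\cl{u_4,u_1}.$$
We work over $k_S$. Any three of the $u_i$ are independent, so neither $\theta$ nor $\theta'$ is interalgebraic with any $u_i$. The field $k_S\cl{u_1,u_2}$ contains neither $u_3$ nor $u_4$. It does not contain $\theta'$ either, since it meets $k_S\cl{u_2,u_3}$ in $k_S\cl{u_2}$. The same applies to the other three fields above. Hence the six elements are pairwise independent, and they form four lines with exactly three points each. Any triple has two points on one of these lines, so there are no other dependent triples.

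Thus we have a representation of $M(K_4)$ in which $u_1,u_2,u_3,u_4$ correspond to a $4$-cycle. By Theorem \ref{gct}, after changing signs, we get points $\xi_i$ of a group over $k_S$ which are interalgebraic with $u_i$ and satisfy $\xi_1+\xi_2+\xi_3+\xi_4=0$. The generic point $\xi_1+\xi_3=-\xi_2-\xi_4$ shows that $13\spl 24$.
\end{proof}

We can now produce the group part of the decomposition. Claim 2 below is a one-dimensional form of the higher arity group configuration theorem of Chernikov, Peterzil and Starchenko \cite{CPS}. We include a proof, since it is short in our case.

\begin{theorem}\label{grouppart}
Let $B\subseteq A$ and $|B|\geqslant 4$. If all splittings of all four-element subsets of $B$ hold, then $u_B$ is standard over $k_B$.
\end{theorem}
\begin{proof}
Replacing $(A,k)$ with $(B,k_B)$ does not change the fields $k_S$ for $S\subseteq B$, so we assume that $A=B$. For a partition $A=U\sqcup U'$ into non-empty parts, the field $k\cl{u_U}\cap k\cl{u_{U'}}$ has transcendence degree at most $|U|+|U'|-(|A|-1)=1$ over $k$. We call a circuit \emph{totally split} if this degree is one for every such partition. In this case, we write the intersection as $k\cl{\theta_U}$ with $\theta_U\in\Omega$.

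\medskip\noindent
{\bf Claim 1}\\
The circuit $u_A$ is totally split.
\begin{proof}[Proof of Claim 1]
If one of the parts is a singleton, there is nothing to prove. Otherwise, let $C:=\Cb(u_U/k_U)$. We have $C\subseteq k_U=k\cl{u_{U'}}$. We also have $C\neq k$, because $u_U$ is independent over $k$ and dependent over $k_U$. It is enough to show that $C\subseteq k_{bb'}$ for all distinct $b,b'\in U'$, since then \eqref{meet} gives $C\subseteq k_{U'}=k\cl{u_U}$.

For $|U|=2$, this is Lemma \ref{cb}. In particular, $\theta_{\{b,b'\}}$ exists for all pairs. For an arbitrary $U$, let
$$k':=k\cl{\theta_{\{b,b'\}},u_{U'\setminus\{b,b'\}}}\subseteq k_U\cap k_{bb'}.$$
The transcendence degree of $k'$ over $k$ is $|U'|-1$, and that of $k'\cl{u_U}=k_{bb'}$ is $|A|-2$. Hence $\dim(u_U/k')=|U|-1=\dim(u_U/k_U)$, so $C\subseteq k'\subseteq k_{bb'}$.
\end{proof}

\noindent
{\bf Claim 2}\\
Every totally split circuit $(u_1,\ldots,u_n)$ with $n\geqslant 4$ is standard.
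\begin{proof}[Proof of Claim 2]
We note first that for a partition as above with $|U'|\geqslant 2$, the family $(\theta_U,u_{U'})$ is again a totally split circuit. It is a circuit, because $\theta_U\in k\cl{u_{U'}}$ and $u_U$ is independent from every proper subfamily of $u_{U'}$. By counting transcendence degrees, $k\cl{u_U}$ and $k\cl{u_{U'}}$ are independent over $k\cl{\theta_U}$. So for non-empty $T\subseteq U'$, Fact \ref{fields}(1) gives
$$\theta_T\in k\cl{u_{U'}}\cap k\cl{u_U,u_{U'\setminus T}}=k\cl{\theta_U,u_{U'\setminus T}},$$
as needed.

We argue by induction on $n$. The case $n=4$ is Lemma \ref{rules}(2). For $n>4$, the circuits $(\theta_{\{1,2\}},u_3,\ldots,u_n)$ and $(u_1,u_2,u_3,\theta_{\{4,\ldots,n\}})$ are standard by the inductive assumption. Let
$$\xi+\xi_3+\ldots+\xi_n=0\ \text{ in } G,\qquad \eta_1+\eta_2+\eta_3+\eta=0\ \text{ in } H$$
be the corresponding relations. The generic point $\eta_1+\eta_2=-\eta_3-\eta$ is rational over both $k\cl{u_1,u_2}$ and $k\cl{u_3,\ldots,u_n}$. Hence it is interalgebraic with $\theta_{\{1,2\}}$, and so with $\xi$. Similarly, $\zeta:=\xi_4+\ldots+\xi_n=-\xi-\xi_3$ is interalgebraic with $\eta$. Lemma \ref{triangle}, applied to $(\xi,\xi_3,\zeta)$ and $(\eta_1+\eta_2,\eta_3,\eta)$, gives a group $Z\leqslant G\times H$. We choose $\xi_1$ with $(\xi_1,\eta_1)\in Z(\Omega)$ and set $\xi_2:=\xi-\xi_1$. Then $(\xi_2,\eta_2)$ lies in a translate of $Z$ by a $k$-point. Thus $\xi_i$ is interalgebraic with $\eta_i$, and so with $u_i$, for $i=1,2$. Finally, $\xi_1+\ldots+\xi_n=0$.
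\end{proof}
The two claims give the result.
\end{proof}

\subsection{Duals of matroids of rank three}\label{secdual}
By a \emph{line} of a matroid, we mean a flat of rank two.

\begin{ass}\label{assdual}
In this subsection, $M$ is a simple matroid of rank three on $E$, the family $u_E$ is a representation of $M^*$ over $k$, and $\ell$ is a line of $M$. For $S\subseteq E$, we set
$$k^S:=k\cl{u_{E\setminus S}}.$$
\end{ass}
Over $k^S$, the family $u_S$ represents the contraction $M^*/(E\setminus S)=(M|S)^*$. So for $S$ of rank three and $X\subseteq S$, we have the following.
\begin{itemize}
\item[(D1)] The family $u_{S\setminus X}$ is independent over $k^S$ if and only if $X$ has rank three in $M$.
\item[(D2)] If $X$ is a line of $M|S$, then $u_{S\setminus X}$ is a circuit over $k^S$.
\end{itemize}
In particular, for $A:=E\setminus\ell$ the family $u_A$ is a circuit over $k$. Splittings and Notation \ref{lower} refer to this circuit, so $k_S=k^{S\cup\ell}$ for $S\subseteq A$.

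We think of $\ell$ as the line at infinity. The next lemma says that parallel pairs give splittings.

\begin{lemma}\label{parallel}
Let $a,a',b,b'\in A$ be distinct. If the lines $aa'$ and $bb'$ of $M$ are different and have a common point $s\in\ell$, then $aa'\spl bb'$.
\end{lemma}
\begin{proof}
We take $t\in\ell\setminus\{s\}$ and $S:=\{s,t,a,a',b,b'\}$. The sets $\{s,a,a'\}$, $\{s,b,b'\}$ and $\{s,t\}$ are lines of $M|S$. By (D2), the families
$$(u_t,u_b,u_{b'}),\qquad (u_t,u_a,u_{a'}),\qquad (u_a,u_{a'},u_b,u_{b'})$$
are circuits over $k^S$. Let $k':=k^S\cl{u_b,u_{b'}}$ and $C:=\Cb(u_a,u_{a'}/k')$. The pair $(u_a,u_{a'})$ has dimension one over $k'$, and also over its subfields $k_{aa'}$ and $k^S\cl{u_t}$. Therefore
$$C\subseteq k_{aa'}\subseteq k\cl{u_A}=k\cl{u_{A\setminus\{b\}}},\qquad C\subseteq k^S\cl{u_t}\subseteq k^S\cl{u_a,u_{a'}}=k^{\{s,t,b,b'\}}.$$
By (D1), the family $u_{E\setminus\{s,t,b\}}$ is independent over $k$. So by Fact \ref{fields}(1), the fields $k\cl{u_{A\setminus\{b\}}}$ and $k^{\{s,t,b,b'\}}$ meet in $k_{bb'}$. We obtain $C\subseteq k_{aa'}\cap k_{bb'}$. Since $(u_a,u_{a'})$ has dimension two over $k_{aa'bb'}$, the field $C$ is not contained in $k_{aa'bb'}$.
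\end{proof}

For the ring part of the decomposition, we use the following configurations.

\begin{definition}
Let $p$ be a prime, and let $I$ be either $\Ff_p$ or $\{0,1,\ldots,p\}\subset\Zz$. A \emph{strip} consists of distinct points $s,t,w\in\ell$ and distinct points $a_i,b_i\in A$ ($i\in I$) such that:
\begin{itemize}
\item the points $a_i$ lie on one line through $s$, and the points $b_i$ lie on another one;
\item the points $t,a_i,b_i$ are collinear for all $i\in I$;
\item the points $w,a_{i+1},b_i$ are collinear whenever $i,i+1\in I$.
\end{itemize}
If $I=\Ff_p$, then the strip is \emph{closed} and its \emph{ring} is $\Lambda:=\Ff_p$. Otherwise, it is \emph{open} and its ring is $\Lambda:=\Zz[1/p]$.
\end{definition}
Closed strips are the Reid geometries, which were used by Gordon \cite{Gordon} to control the characteristic of algebraic representations. We need a statement about their duals.

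\begin{theorem}\label{ringpart}
Consider a strip with ring $\Lambda$, and let
$$B:=\{a_i,b_i\ |\ i\in I\},\qquad S:=B\cup\{s,t,w\}.$$
Suppose that $u_B$ is standard over $k_B$ with group $G$ and points $(\xi_e)_{e\in B}$. Then there is a ring homomorphism $\Lambda\to P(G)$, and $u_s$ is interalgebraic with $\sum_{i\in I} i(\xi_{a_i}+\xi_{b_i})$ over $k^S\cl{u_w}$.
\end{theorem}
\begin{proof}
For $d\in\{s,t,w\}$, let $F_d:=k^S\cl{u_d}$. The other two points of $\{s,t,w\}$ together with any point of $B$ have rank three. So by (D1), any $|B|-1$ of the points $\xi_e$ are independent generic points over $F_d$.

Let $W$ be the vector space of functions $B\to P(G)$ modulo the constant ones. For a subspace $U\leqslant W$, let $F_d\cl{U}$ be the algebraic closure of the field generated over $F_d$ by the points $\sum_e n_e\xi_e$, where $(n_e)\in\Zz^B$ has its class in $U$. Any set of integer vectors whose classes span $U$ gives the same field. Since $F_d\cl{W}$ has transcendence degree $|B|-1=\dim W$ over $F_d$, linearly independent classes give independent generic points. Choosing compatible bases and using Fact \ref{fields}(1), we obtain
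\begin{equation}\label{linmeet}
F_d\cl{U}\cap F_d\cl{U'}=F_d\cl{U\cap U'}.
\end{equation}
For distinct $e,e'\in B$, let $U_{ee'}\leqslant W$ be defined by the equation $f(e)=f(e')$. Then
$$F_d\cl{U_{ee'}}=F_d\cl{u_{B\setminus\{e,e'\}}}.$$
Let $U_d$ be the intersection of the spaces $U_{ee'}$ over all the pairs $e,e'$ which are collinear with $d$.

\medskip\noindent
{\bf Claim}\\
If $\{d,d',d''\}=\{s,t,w\}$, then $u_{d'}\in F_{d''}\cl{U_d}$.
\begin{proof}[Proof of Claim]
Suppose that $d,e,e'$ are collinear. By (D1), the family $(u_{d'},u_{d''},u_{B\setminus\{e,e'\}})$ is dependent over $k^S$, and it becomes independent after removing $u_{d'}$. Hence $u_{d'}\in F_{d''}\cl{U_{ee'}}$, and we apply \eqref{linmeet}.
\end{proof}
By Claim, we have
$$u_s\in F_w\cl{U_t},\qquad u_s\in F_t\cl{U_w},\qquad u_t\in F_w\cl{U_s}.$$
The last two give $u_s\in F_w\cl{U_s+U_w}$. Hence \eqref{linmeet} yields
$$u_s\in F_w\cl{U},\qquad\text{where } U:=U_t\cap(U_s+U_w).$$
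Let a function $f$ represent an element of $U$. We write $f=g+h$, where $g$ and $h$ represent elements of $U_s$ and $U_w$ respectively. Then $f(a_i)=f(b_i)$ for all $i$, and whenever $i,i+1\in I$ we have
$$f(a_{i+1})-f(a_i)=f(a_{i+1})-f(b_i)=g(a_{i+1})-g(b_i)=g(a_0)-g(b_0).$$
So this difference is a constant $\kappa_f\in P(G)$.

For $i\neq 0$, the set $\{t,a_0,a_i\}$ has rank three. By (D1), we get $u_s\notin F_w\cl{U_{a_0a_i}}$. Therefore, for each $i\neq 0$, some $f$ as above satisfies $f(a_i)\neq f(a_0)$.

If the strip is closed, we take $i=1$ and obtain $f$ with $\kappa_f\neq 0$. Going once around $\Ff_p$ gives $p\kappa_f=0$, so $P(G)=\Ff_p$. If the strip is open, we take $i=p$ and obtain $f$ with $p\kappa_f\neq 0$, so $p$ is invertible in $P(G)$. In both cases we have a ring homomorphism $\Lambda\to P(G)$. Moreover, $U$ is spanned by the function taking the value $i$ at $a_i$ and $b_i$. Since $u_s\in F_w\cl{U}\setminus F_w$, the last assertion follows.
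\end{proof}

\section{The main result}
We first describe the plane in which our matroids lie, then we show that many splittings hold in every representation of the dual of a large enough part of it, and finally we compare the resulting groups.

We fix a prime $p$. Let $\Ff$ be the algebraic closure of $\Ff_p$, and let $L$ be the algebraic closure of the rational function field $\Ff(x,y,z)$. \emph{Points} and \emph{lines} are the algebraically closed subfields of $L$ of transcendence degree one and two respectively. For $f\in L\setminus\Ff$, we denote the point $\Ff\cl{f}$ by $[f]$. A finite set $E$ of points carries a simple matroid $M(E)$ of rank at most three, given by transcendence degree. It is algebraic over $\Ff_p$. It is then algebraic over any field of characteristic $p$, since we may take $x,y,z$ independent over this field.

\begin{notation}
We use two \emph{charts}. Each consists of a line $\ell$, a vector space $V$ over a prime field, and a map from $V$ to the points outside $\ell$.
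\begin{enumerate}
\item The \emph{additive chart} is
$$\ell_{\add}:=\Ff\cl{x,y},\qquad V_{\add}:=\ell_{\add}/\Ff,\qquad v\mapsto [z+v].$$
Here $V_{\add}$ is a vector space over $\Ff_p$.
\item The \emph{multiplicative chart} is
$$\ell_{\mul}:=\Ff\cl{x/z,y/z},\qquad V_{\mul}:=\ell_{\mul}^{\times}/\Ff^{\times},\qquad v\mapsto [zv].$$
Here $V_{\mul}$ is divisible and torsion-free, so it is a vector space over $\Qq$.
\end{enumerate}
When we treat both charts at once, we write $V$ additively. For a point $s$ on $\ell$, let $V_s$ be the subspace $s/\Ff$ or $s^\times/\Ff^\times$ of $V$. Each non-zero vector lies in exactly one $V_s$.
\end{notation}

Let $a,b\in V$ be distinct and $a-b\in V_s$. The algebraically closed field generated by the two corresponding points contains $s$ and is not contained in $\ell$. So these points are distinct, and the line through them meets $\ell$ exactly in $s$. A point coming from $c\in V$ lies on this line if and only if $c-a\in V_s$. From now on, we identify $V$ with a set of points. The lines of the chart are the cosets of the subspaces $V_s$, and we call two different cosets of the same $V_s$ \emph{parallel}.

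\begin{definition}
Let $(\ell,V)$ be one of the charts and let $a,a',b,b'\in V$ be distinct. The splitting $aa'\spl bb'$ is \emph{forced} if there is a finite set of points $E_0$, containing $a,a',b,b'$ and at least two points of $\ell$, with the following property. For every finite $E\supseteq E_0$ and every representation $u_E$ of $M(E)^*$ over any algebraically closed field, $aa'\spl bb'$ holds in the circuit $u_{E\setminus\ell}$.
\end{definition}
Taking unions of the sets $E_0$, we obtain three rules from Lemmas \ref{parallel} and \ref{rules}.
\begin{itemize}
\item[(S1)] If the lines $aa'$ and $bb'$ are parallel, then $aa'\spl bb'$ is forced.
\item[(S2)] If $aa'\spl bb'$ and $aa'\spl b'b''$ are forced and $b\neq b''$, then $aa'\spl bb''$ is forced.
\item[(S3)] If two splittings of a four-element set are forced, then so is the third one.
\end{itemize}
The next lemma is the geometric core of the proof. It uses (S3) to split the diagonals of a parallelogram.

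\begin{lemma}\label{midpoint}
Assume that the chart is multiplicative or that $p$ is odd. Let $a_1,a_2,a_3\in V$ be distinct collinear points, and let $b\in V$ lie outside their line. Then $a_1a_2\spl a_3b$ is forced.
\end{lemma}
\begin{proof}
Let $a_3+V_s$ be the line of $a_1,a_2,a_3$. We define
$$d:=\tfrac12(b-a_3),\qquad m_1:=a_1+d,\qquad m_2:=a_2+d,\qquad c:=m_1+m_2-a_3.$$
Since $d,2d\notin V_s$, we have three different parallel lines
$$a_3+V_s\ni a_1,a_2,a_3,\qquad a_3+d+V_s\ni m_1,m_2,\qquad a_3+2d+V_s\ni b,c.$$
In particular, $a_3,m_1,m_2$ are not collinear. So $a_3m_1$ is parallel to $m_2c$, and $a_3m_2$ is parallel to $m_1c$. By (S1) and (S3), the splitting $m_1m_2\spl a_3c$ is forced. If $c\neq b$, then $m_1m_2\spl cb$ is forced by (S1), and we apply (S2). In either case, $m_1m_2\spl a_3b$ is forced.

For $i=1,2$, the lines $a_im_i$ and $a_3b$ both have the direction of $d$. They are different, since $a_i-a_3$ is a non-zero vector of $V_s$. Hence the three splittings
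$$a_3b\spl a_1m_1,\qquad a_3b\spl m_1m_2,\qquad a_3b\spl m_2a_2$$
are forced, and we apply (S2) twice.
\end{proof}

\begin{prop}\label{forced}
Assume that the chart is multiplicative or that $p$ is odd. Let $a,a',b,b'\in V$ be distinct. Then $aa'\spl bb'$ is forced in each of the following cases.
\begin{enumerate}
\item Three of the four points are collinear.
\item No three of them are collinear, and the lines $ab$ and $a'b'$ meet in $V$.
\item They lie in a subspace spanned by non-zero vectors $v\in V_s$ and $v'\in V_t$, where $s\neq t$.
\end{enumerate}
\end{prop}
\begin{proof}
If exactly three points are collinear, then Item $(1)$ is Lemma \ref{midpoint}. If all four are collinear, we take $e\in V$ outside their line. Then $aa'\spl be$ and $aa'\spl eb'$ are forced, and we use (S2).

In Item $(2)$, the common point $e$ of the two lines is different from the four given points. By Item $(1)$, both $aa'\spl be$ and $aa'\spl eb'$ are forced, and we use (S2) again.

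In Item $(3)$, the subspace is not contained in any $V_r$, so it meets each $V_r$ in dimension at most one. Thus collinearity and parallelism in it are those of the affine plane over the prime field. By Item $(1)$, we can assume that no three points are collinear. By Item $(2)$, used also with $b$ and $b'$ exchanged, we can assume that $ab$ is parallel to $a'b'$ and $ab'$ is parallel to $a'b$. Then (S1) and (S3) apply.
\end{proof}

\begin{remark}
Before the main proof, we point out where $M$ and $M^*$ behave differently. Every linear form in $x,y,z$ is $z$ times an element of $\ell_{\mul}$. So a copy of $M(K_4)$ made of linear forms lies entirely in the multiplicative chart. In $L$, this does no harm: the copy has the group $\ga$ and the chart has the group $\gm$. In a representation of the dual, all six elements belong to the single circuit complementary to $\ell_{\mul}$. This will give one relation among the six elements in the group of the chart, which is the hypothesis of Lemma \ref{six}.
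\end{remark}

\begin{theorem}\label{main}
There is a finite set of points $E$ such that $M(E)$ has rank three and $M(E)^*$ is not algebraic over any field.
\end{theorem}
\begin{proof}
We use three configurations. The first one is the closed strip in the additive chart given by
$$a_i=[z+ix],\quad b_i=[z+ix+y]\quad (i\in\Ff_p),\qquad s=[x],\quad t=[y],\quad w=[x-y].$$
Let $B_{\add}$ be the set of its points $a_i,b_i$. The second one is the open strip in the multiplicative chart given by
$$a_i=[z(x/z)^i],\quad b_i=[y(x/z)^i]\quad (0\leqslant i\leqslant p),\qquad s=[x/z],\quad t=[y/z],\quad w=[x/y].$$
Let $B_{\mul}$ be the set of its points $a_i,b_i$. The third one is
$$Q:=D\cup\{[x],[y]\},\qquad\text{where } D:=\{[z],[z+x],[z+y],[z+x+y]\}.$$
For linear forms, algebraic and linear independence agree. Hence $M(Q)\cong M(K_4)$, and $\{[x],[y]\}$ is a line of $M(Q)$. We also have
$$Q\subseteq V_{\mul},\qquad [x],[y],[z]\in Q\cap B_{\mul},\qquad D\subseteq B_{\add}.$$

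\noindent
{\bf Claim}\\
All splittings inside $B_{\add}$ are forced in the additive chart. All splittings inside $B_{\mul}$ and all splittings inside $Q$ are forced in the multiplicative chart.
\begin{proof}[Proof of Claim]
For $B_{\mul}$, and for $B_{\add}$ when $p$ is odd, we use Proposition \ref{forced}(3). If $p=2$, then $B_{\add}$ is the affine plane over $\Ff_2$, and its three splittings are forced by (S1).

A four-element subset of $Q$ which contains a collinear triple is covered by Proposition \ref{forced}(1). Any other one is a $4$-cycle $a,b,c,d$ of $K_4$. Then the lines $ab$ and $cd$ meet in a point of $Q$, and so do the lines $ad$ and $bc$. By Proposition \ref{forced}(2), the first intersection forces $ac\spl bd$ and $ad\spl bc$, and the second one forces $ab\spl dc$.
\end{proof}
Let $E$ be the union of the three configurations and of the finite sets witnessing Claim. Suppose that $u_E$ is a representation of $M(E)^*$ over an algebraically closed field $k$. We use the notation of Assumption \ref{assdual}, writing $\ell_{\add}$ and $\ell_{\mul}$ also for the corresponding lines of $M(E)$. By Claim and Theorem \ref{grouppart}, we have three standard circuits:
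\begin{itemize}
\item $u_{B_{\add}}$ over $k^{B_{\add}\cup\ell_{\add}}$, with a group $G_{\add}$;
\item $u_{B_{\mul}}$ over $k^{B_{\mul}\cup\ell_{\mul}}$, with a group $G_{\mul}$;
\item $u_Q$ over $k^{Q\cup\ell_{\mul}}$, with a group $H$.
\end{itemize}
Over $k^Q$, the family $u_Q$ represents $M(Q)^*\cong M(K_4)$. Let $G$ be the group over $k^Q$ given by Theorem \ref{gct}. We compare these four groups.

Let $T:=\{[x],[y],[z]\}$. By Corollary \ref{invariant}(1), the circuit $u_T$ over $k^{T\cup\ell_{\mul}}$ is standard both with $G_{\mul}$ and with $H$. By Corollary \ref{invariant}(3), we get
$$P(G_{\mul})=P(H).$$

Since $k^{Q\cup\ell_{\mul}}\subseteq k^Q$, there are points $\eta_e\in H(\Omega)$ ($e\in Q$) with sum zero such that $\eta_e$ is interalgebraic with $u_e$ over $k^Q$. By Lemma \ref{six}, we get
$$P(H)=P(G).$$

By (D2), the family $u_D$ is a circuit over $k^Q$. It has four elements, so it corresponds to a $4$-cycle in the configuration of $G$, and hence it is standard over $k^Q$ with group $G$. By Corollary \ref{invariant}(1), it is standard over $k^{D\cup\ell_{\add}}$ with group $G_{\add}$. This field is contained in $k^Q$, since $Q\subseteq D\cup\ell_{\add}$. By Corollary \ref{invariant}(2) and (3), we get
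$$P(G)=P(G_{\add}).$$

Thus $P(G_{\add})=P(G_{\mul})$. By Theorem \ref{ringpart}, applied to the two strips, this field receives ring homomorphisms both from $\Ff_p$ and from $\Zz[1/p]$, which is a contradiction.
\end{proof}

Since $M(E)$ is algebraic over every field of characteristic $p$, the Main Theorem follows. We also obtain the complete answer to the duality question in terms of the characteristic and the rank.

\begin{cor}\label{sharp}
For a field $k$ and an integer $r\geqslant 0$, the following are equivalent.
\begin{enumerate}
\item For every matroid of rank $r$ which is algebraic over $k$, the dual is algebraic over some field.
\item The characteristic of $k$ is zero or $r\leqslant 2$.
\end{enumerate}
\end{cor}
\begin{proof}
Under $(2)$, such a matroid is linear over some field (by \cite{Ing} in the case of characteristic zero). So its dual is linear, and hence algebraic. If $(2)$ fails, we add $r-3$ coloops to the matroid $M(E)$ from Theorem \ref{main}. The result is algebraic over $k$, and its dual has $M(E)^*$ as a restriction.
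\end{proof}

\begin{remark}
We finish with two comments on the scope of the construction.
\begin{enumerate}
\item The set $E$ is explicit. Each splitting in the proof of Theorem \ref{main} is forced by a bounded number of points, which are listed in the proofs of Lemma \ref{midpoint} and Proposition \ref{forced}. Hence $|E|=O(p^4)$. We have not tried to minimize this number.
\item Our matroids have the smallest possible rank, but their duals have large rank. The method says nothing about the opposite extreme, that is, whether a non-algebraic matroid of rank three can have an algebraic dual.
\end{enumerate}
\end{remark}

\end{document}
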